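\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\FB}{\mathrm{FB}}
\newcommand{\CS}{\mathrm{Curve}_S}
\newcommand{\CB}{\mathrm{Curve}_B}
\newcommand{\BS}{\mathrm{Bundle}_S}
\newcommand{\BB}{\mathrm{Bundle}_B}

\allowdisplaybreaks
\title{Constant bounds on the efficiency gap of posted offers\\for trading a divisible item}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Markets for electricity, bandwidth, and computing time match buyers whose value is concave in quantity with sellers whose cost is convex. Incentives and budget balance make efficient trade impossible in such markets. A constant fraction of the optimal gains from trade is known to be attainable when agents trade a single unit, when they are additive, when there are only two of them, or when the market is large. We remove these restrictions. For any number of independent buyers and sellers of a divisible or multi-unit good, we give a mechanism that is Bayesian incentive compatible, ex-post individually rational, never runs a deficit, and obtains an absolute constant fraction of the first-best gains from trade. The marginals of an agent may be arbitrarily correlated, and no regularity is assumed. In our mechanism, one side of the market posts either a price curve or a menu of bundles, and the other side responds. With one buyer and one seller, it follows that the random-offerer mechanism is a constant approximation for any number of units. The analysis slices the agents' curves into single-parameter problems, one per marginal, and shows that what one side loses by being unable to price the slices separately is recovered through the offers of the other side.
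\end{abstract}

\section{Introduction}
Bringing together a seller and a buyer who both hold private information is one of the basic tasks of market design. Its natural objective is the {\em gains from trade}, i.e., the value created for the buyer minus the cost borne by the seller. A planner who knows both numbers trades whenever the difference is positive; her expected gain is called the {\em first best}. Myerson and Satterthwaite~\cite{MS83} proved that, in general, no mechanism attains the first best if the agents are strategic, participate voluntarily, and receive no subsidy.

For a single indivisible item, the loss is now well understood. Deng et al.~\cite{DMSW22} showed that a constant fraction of the first best is obtained by the {\em random-offerer} mechanism, which flips a coin to decide who makes a take-it-or-leave-it offer. The best mechanism always obtains one half, and this is tight~\cite{LQRW26}. Both results extend to markets with many agents who trade one unit each~\cite{BRTW26,BLWZ26,LQW26}. The second one also extends to agents with additive preferences over many items~\cite{BCWWX26}.

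Commodity markets fit neither description. A producer supplies many units at increasing marginal cost, a consumer absorbs many units at decreasing marginal value, and each may deal with many partners. The private information of an agent is a whole curve. She can understate her demand for the last units to obtain the first ones more cheaply, or buy units she does not want to reach a quantity discount. For such {\em multi-unit double auctions}, the known guarantees for the gains from trade require each agent to be small compared to the market~\cite{SHA18}. Is a constant fraction of the first best attainable in every such market? Is it enough to let one side make an offer to the other? We answer both questions affirmatively.

\subsection{Our contribution and techniques}
We consider $n$ buyers with concave valuations and $m$ sellers with convex costs. Each agent draws her curve independently from an arbitrary finitely supported distribution. One side of the market posts an offer of one of two kinds. A {\em curve offer} is an ordinary supply or demand curve. A {\em bundle offer} is a menu of all-or-nothing lots, of which at most one is traded. This gives four mechanisms. Each is Bayesian incentive compatible, ex-post individually rational, and ex-post weakly budget balanced. For the responding side, truthfulness is a dominant strategy.

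Our main result (Theorem~\ref{thm:main}) is that one of the four obtains at least a $1/45672$ fraction of the first best. We have not tried to optimize this constant. What matters is that it depends neither on the numbers of agents and units, nor on the distributions, nor on the shape of the curves. To the best of our knowledge, no constant was known for this setting, even with interim individual rationality and budget balance in expectation. For one buyer and one seller, we obtain the first constant guarantee for the random-offerer mechanism with a divisible good (Corollary~\ref{cor:bilateral}). We also show that, if only curve offers are allowed, the profit of the offering side can be an arbitrarily small fraction of the first best (Theorem~\ref{thm:lower}).

Our starting point is an idea of Caragiannis, Jiang, and Kerentzis~\cite{CJK20}, who study the revenue from selling a divisible item. They treat the marginal value at each point of the item as a single-parameter agent with its own price and selling probability. The sum over all points serves as a benchmark, which they compare to linear pricing over geometrically growing scales. We apply this slicing to both sides of a market. The first best is then a sum of single-unit trading problems, and in each of them one of the two sides has a good price to offer.

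The difficulty is that these prices cannot be offered simultaneously. If the price of the marginal unit decreases with quantity, a rational buyer does not respond point by point. In~\cite{CJK20}, the benchmark is justified by assuming shortsighted buyers, and linear pricing loses a logarithmic factor against it. We can afford neither the assumption nor the loss, and we avoid both by a dichotomy. If demand and supply approach each other gradually, then the gains from trade consist of variation {\em within} the two curves. Each side can collect its own variation with a curve offer. If they cross abruptly, then the responder accepts only lots whose size is close to the crossing quantity. A menu of bundles of well-separated sizes then implements the point-by-point prices.

Bundles do not suit many small agents, who would have to cooperate in order to buy or supply a lot. Here we use independence. A quantity is demanded at a given price either with constant probability or, essentially, because one buyer demands a large part of it. Curve offers handle the first case, and bundles are needed only between one large buyer and one large seller.

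\subsection{Related work}
The factor $8.23$ of Deng et al.~\cite{DMSW22} for the random offerer was improved to $3.15$ by Fei~\cite{F22}. Hartline and Wang~\cite{HW25} gave a short geometric proof of the factor $4$, which we reproduce as Lemma~\ref{lem:unit}. Brustle et al.~\cite{BCWZ17} introduced mechanisms in which a whole side of a single-parameter market acts as the offerer. Babaioff et al.~\cite{BRTW26} proved that these approximate the first best in matching markets, and gave payments that are ex-post individually rational and ex-post weakly budget balanced. Bei et al.~\cite{BWZ26} improved the factor to $e$. Our mechanisms are multi-unit counterparts of theirs.

Cai et al.~\cite{CGMZ21} initiated the worst-case study of gains from trade with a multi-parameter agent. They obtained polylogarithmic guarantees for one constrained-additive buyer with independent item values. The strongest multi-parameter result we know is due to Bergemann et al.~\cite{BCWWX26}. For additive values and costs under downward-closed feasibility constraints, they show by duality that some interim individually rational mechanism obtains half of the first best. This covers one buyer and one seller of a divisible good, by viewing each quantity as an item and allowing one item to be traded, but it gives no guarantee for the random offerer. It does not cover our markets, since a concave value is not additive over trades with different sellers. Viewing each marginal as an item does not help: a buyer always enjoys an initial segment of her marginals, and this constraint is not downward closed.

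For divisible and multi-unit bilateral trade, Blumrosen and Dobzinski~\cite{BD21} and Gerstgrasser et al.~\cite{GGKLS19} approximate the social welfare. This objective includes the value of the seller's endowment, so these results imply nothing for the gains from trade. Segal-Halevi et al.~\cite{SHA18}, extending the large-market guarantee of McAfee~\cite{M92}, give a prior-free multi-unit double auction with dominant strategies. Its guarantee is meaningful only when the efficient volume is large relative to the size of an agent. Finally, pricing one marginal unit at a time is the demand-profile method of nonlinear pricing; see Wilson~\cite{W93}.

\subsection{Roadmap}
Section~\ref{sec:prelim} defines the model and the four mechanisms and proves their incentive properties. Section~\ref{sec:bilateral} treats trade between two agents and contains the lower bound. Section~\ref{sec:multi} reduces general markets to that case. Open problems are collected in Section~\ref{sec:open}.

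\section{Concepts, techniques, and notation}\label{sec:prelim}
We work with discrete units, of which each agent trades at most $k$. None of our bounds depends on $k$, and Corollary~\ref{cor:divisible} passes to perfect divisibility. Buyer $i\in[n]$ has marginal values $v_i(1)\geq\dots\geq v_i(k)$ and value $V_i(q)=\sum_{x\leq q}v_i(x)$ for $q$ units. Seller $l\in[m]$ has marginal costs $c_l(1)\leq\dots\leq c_l(k)$ and cost $C_l(q)=\sum_{x\leq q}c_l(x)$. Utilities are quasi-linear. The agents draw these vectors independently from known distributions with finite supports. The coordinates of a vector may be arbitrarily correlated.

We allow the marginals to be any real numbers. The model is then invariant under the {\em mirror} operation, which negates all marginals and prices and exchanges buyers with sellers. Hence, every statement about sellers has a mirror statement about buyers.

The {\em market demand} $v(x)$ is the $x$-th largest of all marginal values, and is $-\infty$ for $x>nk$. The {\em market supply} $c(x)$ is the $x$-th smallest of all marginal costs, and is $+\infty$ for $x>mk$. For a non-increasing curve $f$ and a non-decreasing curve $h$, let $G(f,h)=\sum_{x\geq 1}(f(x)-h(x))^+$. The first best is $\FB=\E[G(v,c)]$. We write
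\[
a(x,p)=\Pr[v(x)\geq p] \qquad\text{and}\qquad b(x,p)=\Pr[c(x)\leq p].
\]
Both are non-increasing in $x$. Since the two sides are independent,
\begin{align}\label{eq:fb}
\FB=\sum_{x\geq 1}\int_{-\infty}^{\infty}a(x,p)\,b(x,p)\ud p.
\end{align}

A mechanism is {\em Bayesian incentive compatible} (BIC) if truthful reporting maximizes the expected utility of each agent when the others are truthful. It is {\em ex-post individually rational} (IR) if a truthful agent never has negative utility. It is {\em ex-post weakly budget balanced} (WBB) if the buyers always pay at least as much as the sellers receive.

\subsection{Trading an indivisible item with a take-it-or-leave-it offer}
We need the single-unit guarantee in a form that specifies the prices. The statement and its proof follow~\cite{DMSW22,HW25}.

\begin{lemma}\label{lem:unit}
Let $\alpha$ be a finitely supported random variable. There are a non-decreasing function $\pi$ with $\pi(\gamma)\geq\gamma$ and a random variable $\beta\leq\alpha$, jointly distributed with $\alpha$, such that for every real $\gamma$,
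\[
\E[(\alpha-\gamma)^+]\leq 2(\pi(\gamma)-\gamma)\Pr[\alpha\geq\pi(\gamma)]+2\,\E[(\alpha-\beta)\one\{\beta\geq\gamma\}].
\]
Moreover, $\beta$ lies in the support of $\alpha$, and so does $\pi(\gamma)$ unless it equals $\gamma$.
\end{lemma}

\begin{proof}
Let $Q(t)=\max\{p:\Pr[\alpha\geq p]\geq t\}$ and write $\alpha=Q(U)$ with $U$ uniform on $(0,1]$. Set $\beta=Q(2U)$ if $U\leq 1/2$ and $\beta=\alpha$ otherwise. For $u=\Pr[\alpha\geq\gamma]$, set $\pi(\gamma)=Q(u/2)$ if $u>0$ and $\pi(\gamma)=\gamma$ otherwise. The inequality is trivial for $u=0$. For $u>0$, since $Q(t)\geq\gamma$ exactly when $t\leq u$,
\[
\E[(\alpha-\beta)\one\{\beta\geq\gamma\}]=\int_0^{u/2}(Q(t)-Q(2t))\ud t=\frac12\int_0^u(Q(t)-\gamma)\ud t-\int_{u/2}^u(Q(t)-\gamma)\ud t.
\]
The first term on the right is $\frac12\E[(\alpha-\gamma)^+]$. The last integral is at most $\frac u2(\pi(\gamma)-\gamma)$, and $\frac u2\leq\Pr[\alpha\geq\pi(\gamma)]$.
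\end{proof}

\subsection{Curve offers and bundle offers}
We define the offers of the sellers; those of the buyers are their mirror images. Prices are taken from the finite set $P$ of all averages of two, possibly equal, numbers that occur as marginals in the supports.

A {\em curve offer} is a list of entries $(l_1,\pi(1)),\dots,(l_N,\pi(N))$ with non-decreasing prices in $P$, in which each seller appears at most $k$ times. The $y$-th entry that names seller $l$ stands for her $y$-th unit. The buyers may acquire any initial segment of the list and split it among themselves, at most $k$ units each.

A {\em bundle offer} is a set of entries $(l,q,\pi)\in[m]\times[k]\times P$. Such an entry offers $q$ units of seller $l$ for the total price $q\pi$. At most one entry is sold, and it goes to a single buyer.

In both cases, the buyers respond through the VCG mechanism~\cite{V61,C71,G73}. It selects a permitted outcome that maximizes their total value minus the total asked price. If $W$ is this maximum and $W_{-i}$ is the maximum when buyer $i$ gets nothing, then buyer $i$ pays $V_i(q_i)-(W-W_{-i})$ for her $q_i$ units. For a curve offer, ties are broken towards the longest segment, so the $x$-th entry is sold exactly when $v(x)\geq\pi(x)$. For a bundle offer, ties are broken by a fixed order on all conceivable outcomes.

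The {\em margin} of an entry is its asked price minus the cost of the units it stands for. The {\em profit} of an offer is the expected total margin of the entries sold, where the expectation is over the buyers. We denote by $\CS$ the expectation, over the sellers' costs, of the maximum profit of a curve offer. We define $\BS$ in the same way for bundle offers, and $\CB$ and $\BB$ for the buyers.

We use curve offers only through the following observation. Let $\pi(1)\leq\dots\leq\pi(N)$ be prices in $P$ with $N\leq mk$. The sellers can list their $N$ cheapest units in order of cost and ask $\max\{\pi(x),c(x)\}$ for the $x$-th one. This offer has profit at least
\begin{align}\label{eq:ask}
\sum_{x\leq N}(\pi(x)-c(x))^+\,a(x,\pi(x)).
\end{align}
Likewise, for non-increasing bids $\beta(1),\dots,\beta(N)$ in $P$ with $N\leq nk$, the buyers have a curve offer with profit at least
\begin{align}\label{eq:bid}
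\sum_{x\leq N}(v(x)-\beta(x))^+\,b(x,\beta(x)).
\end{align}

\subsection{From offers to mechanisms}
The agents of the offering side compete with each other, so we must give them a reason to reveal their curves.

\begin{lemma}\label{lem:mech}
For each of $\CS$, $\CB$, $\BS$, and $\BB$, there is a BIC, ex-post IR, and ex-post WBB mechanism whose expected gains from trade are at least that quantity. Truthful reporting is a dominant strategy for the responding side.
\end{lemma}

\begin{proof}
Let the sellers be the offering side, and fix the kind of offer. Deleting entries from an offer decreases neither the selling probability nor the margin of any remaining entry. Indeed, in a curve offer, a remaining entry moves forward in the list and stands for a unit that is no more costly. In a bundle offer, it keeps its margin and has fewer competitors. By deleting all entries with negative margin, we see that some maximum-profit offer has only non-negative margins. The mechanism posts such an offer $o$ for the reported costs and lets the buyers respond.

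Since $o$ does not depend on the buyers' reports, VCG is dominant-strategy truthful and ex-post IR for them. We claim that their payments cover the total asked price. For a bundle offer, the winner $i$ pays the asked price plus $W_{-i}\geq 0$, and the others pay nothing. For a curve offer, let $A(q)=\sum_{x\leq q}\pi(x)$ and suppose that $q>0$ units are sold. The other buyers could keep their units without buyer $i$, so she pays at least $A(q)-A(q-q_i)$. This is at least $\frac{q_i}{q}A(q)$ because $A$ is convex and $A(0)=0$. Summing over $i$ proves the claim. In particular, the gains from trade are at least the total margin of the entries sold, which gives the stated guarantee.

It remains to pay the sellers. With respect to the reported costs, let $\Pi$ be the profit of $o$ and $\Phi_l$ the part of it due to the entries of seller $l$. Let $\Pi_{-l}$ be the maximum profit of an offer that does not name $l$. Deleting her entries from $o$ shows that $0\leq\Pi-\Pi_{-l}\leq\Phi_l$. Set $\lambda_l=(\Pi-\Pi_{-l})/\Phi_l\in[0,1]$, with $\lambda_l=0$ if $\Phi_l=0$. Seller $l$ receives the reported cost of the units she delivers, plus $\lambda_l$ times the total margin of her sold entries. This amount lies between her reported cost and the asked price of these entries. Hence, the mechanism is ex-post IR and ex-post WBB.

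Fix any reports of the other sellers and let the buyers be truthful. The expected utility of seller $l$ is $\Pi-\Pi_{-l}$ plus the expected difference between the reported and the true cost of her delivered units. This equals the profit of $o$, evaluated with her {\em true} costs and the reports of the other sellers, minus $\Pi_{-l}$. Her report does not affect $\Pi_{-l}$, and a truthful report makes the mechanism maximize the first term. Thus, the mechanism is BIC.
\end{proof}

\section{Warming up: the bilateral case}\label{sec:bilateral}
This section handles one buyer and one seller. In order to reuse the result as a black box, we prove it for any market, but only for the gains generated by the {\em envelopes}
\[
\hat v(x)=\max_{i\in[n]}v_i(x)\qquad\text{and}\qquad\hat c(x)=\min_{l\in[m]}c_l(x),
\]
with $\hat v(x)=-\infty$ and $\hat c(x)=+\infty$ for $x>k$. The envelopes are independent and monotone, and satisfy $\hat v\leq v$ and $\hat c\geq c$. For $n=m=1$, they are the curves of the two agents.

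We slice the envelopes at the powers of $9$. Let $K=\lfloor\log_9k\rfloor$ and, for $j=0,\dots,K$, let
\[
\alpha_j=\hat v(9^j),\qquad\gamma_j=\hat c(9^j),\qquad g_j=\alpha_j-\gamma_j.
\]
The gaps $g_j$ are non-increasing; we set $g_{K+1}=-\infty$ and $\Delta_j=g_j-g_{j+1}$. Define
\[
H=\sum_{j=0}^K9^jg_j^+\qquad\text{and}\qquad Z=\sum_{j=0}^{K-1}9^j\Delta_j\one\{\Delta_j\leq 2g_j\}.
\]
Each of the $8\cdot9^j$ units $x\in[9^j,9^{j+1})$ has $\hat v(x)-\hat c(x)\leq g_j$, so
\begin{align}\label{eq:GH}
G(\hat v,\hat c)\leq 8H.
\end{align}
The quantity $Z$ measures the gradual part of the decrease of the gap. We need three lemmas. The first one introduces the point-by-point benchmark, in the spirit of~\cite{CJK20}.

\begin{lemma}\label{lem:benchmark}
There are markups $\mu_j\geq0$, determined by $\gamma_j$, and markdowns $\nu_j\geq 0$, determined by $\alpha_j$, such that $\gamma_j+\mu_j/2\in P$, $\alpha_j-\nu_j/2\in P$, and $\E[H]\leq2\,\E[L_S]+2\,\E[L_B]$, where
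\[
L_S=\sum_{j=0}^K9^j\mu_j\one\{g_j\geq\mu_j\}\qquad\text{and}\qquad L_B=\sum_{j=0}^K9^j\nu_j\one\{g_j\geq\nu_j\}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:unit} to $\alpha_j$ and average over the independent variable $\gamma=\gamma_j$. Let $\mu_j=\pi(\gamma_j)-\gamma_j$. Given $\alpha_j$, replace $\beta$ by a realization that maximizes $(\alpha_j-\beta)\Pr[\gamma_j\leq\beta]$, and let $\nu_j=\alpha_j-\beta$. Multiply the resulting inequality by $9^j$ and sum over $j$.
\end{proof}

The second lemma shows that each side can collect the gradual variation of its own curve.

\begin{lemma}\label{lem:gradual}
It holds that $\E[Z]\leq\frac94(\CS+\CB)$.
\end{lemma}

\begin{proof}
For $j<K$, write $\Delta_j=d_j+e_j$ with $d_j=\alpha_j-\alpha_{j+1}\geq0$ and $e_j=\gamma_{j+1}-\gamma_j\geq0$. Let the sellers ask $\pi(x)=\gamma_j+e_j/2\in P$ for each unit $x\in(9^{j-1},9^j]$. These prices are non-decreasing. There are at least $\frac89\cdot9^j$ such units, and each has $c(x)\leq\gamma_j$ and $v(x)\geq\alpha_j$. So $\pi(x)-c(x)\geq e_j/2$, and $v(x)\geq\pi(x)$ whenever $e_j\leq2g_j$. By (\ref{eq:ask}),
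\[
\CS\geq\frac49\,\E\Big[\sum_{j<K}9^je_j\one\{e_j\leq2g_j\}\Big].
\]
The mirror inequality holds for $\CB$ and $d_j$. Since $\Delta_j\leq2g_j$ implies both $e_j\leq 2g_j$ and $d_j\leq2g_j$, adding the two inequalities proves the lemma.
\end{proof}

The third lemma shows that, up to the gradual part, bundles implement the benchmark against fully rational responders.

\begin{lemma}\label{lem:abrupt}
It holds that $\E[L_S]\leq\frac18\E[H]+\frac{201}{8}\E[Z]+4\,\BS$. The same holds for $L_B$ and $\BB$.
\end{lemma}

\begin{proof}
For $j\leq K$, let {\em bundle $j$} consist of $9^j$ units of a seller $l$ with $c_l(9^j)=\gamma_j$, at the unit price $\gamma_j+\mu_j/2$. These units cost her at most $9^j\gamma_j$, so the margin of the bundle is at least $9^j\mu_j/2\geq0$. Consider the offer of all even bundles and the offer of all odd bundles, and let $R_0,R_1\geq 0$ be their realized margins. Both offers depend only on the sellers' costs, so $\E[R_0],\E[R_1]\leq\BS$. It suffices to prove, for every profile, that
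\begin{align}\label{eq:pointwise}
L_S\leq\tfrac18H+\tfrac{201}{8}Z+2(R_0+R_1).
\end{align}

If $g_0\leq0$, then $L_S=0$. Otherwise, let $J$ be the last index with $g_J>0$, and let
\[
Y=9^Jg_J\qquad\text{and}\qquad T=\sum_{j<J}9^j\Delta_j.
\]
Clearly, $Y\leq H$. Also, $T\leq Z$, because $\Delta_j<g_j$ for $j<J$. Writing $g_j=g_J+\sum_{r=j}^{J-1}\Delta_r$ and using $8\sum_{j\leq r}9^j<9^{r+1}$, we obtain
\begin{align}\label{eq:prefix}
8\sum_{j\leq s}9^jg_j\leq9^{s+1}g_J+9T\qquad\text{for every }s\leq J.
\end{align}
The terms of $L_S$ with $j>J$ vanish. By (\ref{eq:prefix}) with $s=J-1$, the terms with $j<J$ sum to at most $(Y+9T)/8\leq\frac18H+\frac98Z$. It remains to bound the $J$-th term by $24Z+2(R_0+R_1)$. We may assume that $g_J\geq\mu_J$, and then this term is $9^J\mu_J\leq Y$. We distinguish between two cases.

\paragraph{Case 1: $T>Y/24$ or $g_{J+1}\geq-g_J$.} If $T>Y/24$, then $Y\leq24Z$. If $g_{J+1}\geq-g_J$, then $J<K$ and $g_J\leq\Delta_J\leq2g_J$, so $Y\leq Z$. Either way, the term is at most $24Z$.

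\paragraph{Case 2: $T\leq Y/24$ and $g_{J+1}<-g_J$.} We show that the offer containing bundle $J$ sells exactly this bundle. Then $9^J\mu_J\leq2(R_0+R_1)$, as needed.

A buyer with $v_i(9^J)=\alpha_J$ values bundle $J$ at no less than $9^J\alpha_J$. Her value exceeds its price by at least $9^J(g_J-\mu_J/2)\geq Y/2>0$. On the other hand, the value of any buyer for any bundle $j$ exceeds its price by at most
\[
\Gamma_j=\sum_{x\leq9^j}(\hat v(x)-\hat c(x)),
\]
because the unit price is at least $\gamma_j\geq\hat c(x)$ for $x\leq9^j$. The other bundles of the offer have $|j-J|\geq2$. For $j\leq J-2$, inequality (\ref{eq:prefix}) with $s=J-2$ gives
\[
\Gamma_j\leq8\sum_{r\leq J-2}9^rg_r\leq\frac Y9+9T\leq\frac{35}{72}Y<\frac Y2.
\]
For $j\geq J+2$, there are at least $72\cdot9^J$ units $x\in[9^{J+1},9^j]$, each with $\hat v(x)-\hat c(x)\leq g_{J+1}<-g_J$. Applying (\ref{eq:prefix}) with $s=J$ to the earlier units gives $\Gamma_j\leq9Y+9T-72Y<0$. Hence, VCG sells bundle $J$.

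\medskip
This proves (\ref{eq:pointwise}). The quantities $H$ and $Z$ are invariant under the mirror operation, so the same argument applies to $L_B$.
\end{proof}

We can now combine the three lemmas.

\begin{theorem}\label{thm:envelope}
In every market,
\[
\E[G(\hat v,\hat c)]\leq3618\,(\CS+\CB)+128\,(\BS+\BB).
\]
\end{theorem}

\begin{proof}
Lemmas~\ref{lem:benchmark} and~\ref{lem:abrupt} give $\E[H]\leq\frac12\E[H]+\frac{201}{2}\E[Z]+8(\BS+\BB)$. Therefore, $\E[H]\leq201\,\E[Z]+16(\BS+\BB)$. The theorem follows by Lemma~\ref{lem:gradual} and inequality (\ref{eq:GH}).
\end{proof}

In the multi-unit random-offerer mechanism, a fair coin selects one of the two agents. She posts a tariff, i.e., a price for each quantity she is willing to trade, so as to maximize her expected profit. The other agent picks a favorite quantity, breaking ties as the offerer prescribes. Money passes directly between the agents, so the budget is exactly balanced.

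\begin{cor}\label{cor:bilateral}
For one buyer and one seller with any number of units, the random-offerer mechanism has expected gains from trade at least $\FB/7492$.
\end{cor}

\begin{proof}
A single responder pays exactly the asked price under VCG, so both kinds of offers are tariffs. Hence, the optimal expected profits $\Pi_S$ and $\Pi_B$ of the two agents satisfy $\FB\leq3746(\Pi_S+\Pi_B)$ by Theorem~\ref{thm:envelope}. The responder has non-negative utility, so the expected gains from trade are at least $(\Pi_S+\Pi_B)/2$.
\end{proof}

\subsection{A lower bound}
The bundle terms cannot be dropped from Theorem~\ref{thm:envelope}. In particular, linear prices do not secure a constant fraction of the first best as profit, even if we may choose the side that posts them.

\begin{theorem}\label{thm:lower}
For every $\varepsilon>0$, there is an instance with one buyer and one seller in which $\CS+\CB\leq\varepsilon\cdot\FB$, even if arbitrary real prices are allowed.
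\end{theorem}

\begin{proof}
A {\em ladder} consists of values $h_1,\dots,h_N$, positive weights $w_1,\dots,w_N$, and finitely many equally likely non-decreasing cost sequences $s=(s_1,\dots,s_N)$. Define
\begin{align*}
F&=\sum_tw_t\,\E[(h_t-s_t)^+],\qquad B=\sum_tw_t\max_\beta\,(h_t-\beta)\Pr[s_t\leq\beta],\\
S(s)&=\sup_{\pi_1\leq\dots\leq\pi_N}\sum_tw_t(\pi_t-s_t)^+\one\{\pi_t\leq h_t\}.
\end{align*}
These do not change if we shift all values and costs, or if we scale them and scale the weights inversely. So we can always place the values and costs in $[0,1]$.

Fix an integer $L\geq 1$. We claim that, for every integer $d\geq0$, there is a ladder with $F=d$, $B\leq2d/L$, and $S(s)\leq1+d/L$ for every $s$. For $d=0$, take the empty ladder. Given a ladder for $d$ in $[0,1]$, we build a new one. It starts with a position of value $0$ and weight $1/L$, followed by blocks $\ell=L,L-1,\dots,1$. Block $\ell$ is a copy of the old ladder, shifted to $[-2^\ell,-2^\ell+1]$, with its weights multiplied by $2^\ell/L$. The cost sequence has class $\ell\in[L]$ with probability $2^{-\ell}$, and is identically $0$ otherwise. A sequence of class $\ell$ equals $-2^\ell$ before block $\ell$, follows a random sequence of the old ladder within that block, and equals $0$ afterwards.

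Only class $\ell$ has costs below the values of block $\ell$. Hence, the blocks together contribute $d$ to $F$ and at most $2d/L$ to $B$. The first position contributes $1$ to $F$ and at most $2/L$ to $B$. Now take a sequence of class $\ell$. If $\pi_1>-2^\ell+1$, then block $\ell$ earns nothing, and the first position earns at most $2^\ell/L$. Otherwise, the first position earns at most $1/L$, and block $\ell$ earns at most $(2^\ell/L)(1+d/L)$. Thus, $\E[S(s)]\leq1+(d+1)/L$.

To obtain this bound for every sequence, index the equally likely sequences, with repetitions, by the residues modulo some $R$. Concatenate $R$ copies of the new ladder, each shifted above the previous one, and divide the weights by $R$. Sequence $\omega$ follows sequence $\omega+r$ in the $r$-th copy. This preserves $F$ and $B$, and bounds each $S(s)$ by the previous expectation. The claim follows.

Take the ladder for $d=L$, placed in $[0,1]$, so that $F=L$, $B\leq2$, and $S(s)\leq2$. For a large integer $M$, let $q_0=0$, $q_t=M^t$, and $k=q_N$. The seller has marginal cost $s_t$ for the units in $(q_{t-1},q_t]$. With probability $\delta w_t/(q_t-q_{t-1})$, the buyer has type $t$: her marginal value is $h_t$ for the first $q_t$ units and $0$ afterwards. Here, $\delta>0$ is small enough for these probabilities to sum to at most $1$. With the remaining probability, all her marginals are $0$.

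We have $\FB\geq\delta L$. Units with marginal value $0$ generate no profit. Trades of type $t$ on the units in $(q_{t-1},q_t]$, summed over $t$, contribute at most $\delta B$ to $\CB$. They contribute at most $2\delta$ to $\CS$, as one sees by selecting the most profitable unit of each interval. Trades of type $t$ on earlier units contribute at most $\delta w_t/(M-1)$ to each of the two. For large $M$, we get $\CS+\CB\leq5\delta\leq(5/L)\FB$.
\end{proof}

\section{The multi-agent case: a black-box reduction}\label{sec:multi}
We now prove our main result, by relating the market curves to their envelopes and invoking Theorem~\ref{thm:envelope}.

\begin{theorem}\label{thm:main}
For any number of independent buyers with concave valuations and sellers with convex costs, and any number of units,
\[
\FB\leq22068\,(\CS+\CB)+768\,(\BS+\BB).
\]
Consequently, some BIC, ex-post IR, and ex-post WBB mechanism has expected gains from trade at least $\FB/45672$.
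\end{theorem}

\begin{proof}
Let $\eta=1/12$. Define the {\em typical supply} $\sigma(x)=\min\{p:b(x,p)\geq\eta\}$, with $\sigma(x)=+\infty$ for $x>mk$. Define the {\em typical demand} $\tau(x)=\max\{p:a(x,p)\geq\eta\}$, with $\tau(x)=-\infty$ for $x>nk$. These curves are deterministic, $\sigma$ is non-decreasing, and $\tau$ is non-increasing. The proof has two steps. Lemma~\ref{lem:typical} shows that curve offers suffice against a typical curve. Lemma~\ref{lem:split} shows that the remaining gains are due to the envelopes.

\begin{lemma}\label{lem:typical}
It holds that $\eta\,\E[G(v,\sigma)]\leq2\,\CS+3\,\CB$ and $\eta\,\E[G(\tau,c)]\leq3\,\CS+2\,\CB$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to prove the first inequality. The units with $v(x)\geq\sigma(x)$ form an initial segment $\{1,\dots,X\}$. Let $\alpha=\min\{v(X),\sigma(X+1)\}$, where $v(0)=+\infty$. This is a market-clearing price for $v$ and $\sigma$. It is finite, lies in $P$, and is determined by the buyers' types. We have $\sigma(x)\leq\alpha\leq v(x)$ for $x\leq X$, and $\sigma(x)\geq\alpha$ for $x>X$. Hence,
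\begin{align}\label{eq:surplus}
G(v,\sigma)=\sum_{x\leq X}(v(x)-\alpha)+\sum_{x\leq mk}(\alpha-\sigma(x))^+,
\end{align}
and
\begin{align}\label{eq:inside}
\sigma(x)<\alpha\quad\text{implies}\quad x\leq X\text{ and }v(x)\geq\alpha.
\end{align}
If the buyers bid $\alpha$ for each of the first $X$ units, then each bid is accepted with probability at least $\eta$. By (\ref{eq:bid}), the first sum in (\ref{eq:surplus}) has expectation at most $\CB/\eta$.

For the second sum, take $\pi$ and $\beta$ from Lemma~\ref{lem:unit} for the random variable $\alpha$, and write $\pi_x=\pi(\sigma(x))$. Applying that lemma with $\gamma=\sigma(x)$ for every $x\leq mk$, we get
\begin{align}\label{eq:two}
\E\Big[\sum_x(\alpha-\sigma(x))^+\Big]\leq2\sum_x(\pi_x-\sigma(x))\Pr[\alpha\geq\pi_x]+2\,\E\Big[\sum_x(\alpha-\beta)\one\{\beta\geq\sigma(x)\}\Big].
\end{align}
The prices $\pi_x\in P$ are non-decreasing in $x$. If $\pi_x>\sigma(x)$, then $\Pr[\alpha\geq\pi_x]\leq a(x,\pi_x)$ by (\ref{eq:inside}). Also, $\E[(\pi_x-c(x))^+]\geq\eta(\pi_x-\sigma(x))$ by the definition of $\sigma$. By (\ref{eq:ask}), the first sum on the right of (\ref{eq:two}) is at most $\CS/\eta$.

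Next, let the buyers draw $\beta$ conditionally on $\alpha$ and bid it for each of the first $X$ units. A unit contributes to the last sum in (\ref{eq:two}) only if $\sigma(x)\leq\beta<\alpha$. In that case, $x\leq X$ and $v(x)\geq\alpha$ by (\ref{eq:inside}), and $b(x,\beta)\geq\eta$. By (\ref{eq:bid}), this sum has expectation at most $\CB/\eta$. Combining the three bounds proves the lemma.
\end{proof}

\begin{lemma}\label{lem:split}
It holds that $\FB\leq6\,\E[G(v,\sigma)]+6\,\E[G(\tau,c)]+6\,\E[G(\hat v,\hat c)]$.
\end{lemma}

\begin{proof}
Let $\hat a(x,p)=\Pr[\hat v(x)\geq p]$ and $\hat b(x,p)=\Pr[\hat c(x)\leq p]$. We first show that
\begin{align}\label{eq:hj}
a(3x-2,p)\leq\hat a(x,p)+a(x,p)^2.
\end{align}
This is a form of the inequality of Hoffmann-J{\o}rgensen~\cite{HJ74}. Let $D_i$ be the number of marginals of buyer $i$ that are at least $p$. These variables are independent. We have $a(x,p)=\Pr[\sum_iD_i\geq x]$ and $\hat a(x,p)=\Pr[\max_iD_i\geq x]$. Let $I$ be the first index with $D_1+\dots+D_I\geq x$, if there is one. Suppose that $\sum_iD_i\geq3x-2$ and $\max_iD_i\leq x-1$. Then $I$ exists and $D_1+\dots+D_I\leq2x-2$, so $\sum_{i>I}D_i\geq x$. The probability of this is at most $\sum_t\Pr[I=t]\Pr[\sum_{i>t}D_i\geq x]\leq a(x,p)^2$. This proves (\ref{eq:hj}), and its mirror image holds for $b$ and $\hat b$.

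Now fix $x$ and $p$. Abbreviate $a(x,p)$, $b(x,p)$, $\hat a(x,p)$, $\hat b(x,p)$ as $a,b,\hat a,\hat b$, and let $a'=a(3x-2,p)\leq a$ and $b'=b(3x-2,p)\leq b$. If $a<\eta$ and $b<\eta$, then (\ref{eq:hj}), its mirror image, and $\hat a\leq a$ give
\[
a'b'\leq\hat ab'+\eta ab\leq\hat a\hat b+2\eta ab.
\]
If $b\geq\eta$, then $p\geq\sigma(x)$ and $a'b'\leq a$. If $a\geq\eta$, then $p\leq\tau(x)$ and $a'b'\leq b$. So, in all cases,
\[
a'b'\leq a\,\one\{p\geq\sigma(x)\}+b\,\one\{p\leq\tau(x)\}+\hat a\hat b+2\eta ab.
\]
Integrate over $p$ and sum over $x$. By (\ref{eq:fb}) and monotonicity in $x$, the left side becomes at least $\FB/3$. The right side becomes $\E[G(v,\sigma)]+\E[G(\tau,c)]+\E[G(\hat v,\hat c)]+\FB/6$. Rearranging proves the lemma.
\end{proof}

Lemmas~\ref{lem:typical} and~\ref{lem:split} yield $\FB\leq360(\CS+\CB)+6\,\E[G(\hat v,\hat c)]$. Theorem~\ref{thm:envelope} now gives the stated inequality. Its four coefficients sum to $45672$, so one of the four mechanisms of Lemma~\ref{lem:mech} has the stated guarantee.
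\end{proof}

Since the constant does not depend on $k$, the result extends to perfect divisibility.

\begin{cor}\label{cor:divisible}
Suppose that each agent can trade any quantity in $[0,1]$. Let the valuations be continuous and concave and the costs continuous and convex, all vanishing at $0$ and drawn independently from finitely supported distributions. Then some BIC, ex-post IR, and ex-post WBB mechanism obtains at least a $1/46000$ fraction of the first best.
\end{cor}

\begin{proof}
Allow only multiples of $1/k$ to be traded and apply Theorem~\ref{thm:main}. Round every quantity of an efficient allocation down to such a multiple, and then remove at most $n+m$ further units to equalize the amounts bought and sold. Each quantity changes by at most $(n+m+1)/k$. By continuity, the first best of the restricted market converges to the original one as $k$ grows, so a large enough $k$ suffices.
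\end{proof}

\section{Extensions and open problems}\label{sec:open}
We have shown that posted offers obtain a constant fraction of the first-best gains from trade in every market for a divisible good with independent concave buyers and convex sellers. Our constant is surely far from the truth. The single-unit bound of~\cite{LQRW26} shows that no fraction above $1/2$ is possible, and determining the right value for posted offers is open even with two agents.

Independence {\em within} a side of the market is used only in inequality (\ref{eq:hj}). In particular, Lemma~\ref{lem:mech}, Theorem~\ref{thm:envelope}, and Lemma~\ref{lem:typical} hold whenever the buyers, as a group, are independent of the sellers. We do not know whether Theorem~\ref{thm:main} holds under this weaker assumption, which would allow common shocks to demand or supply.

Our mechanisms are dominant-strategy truthful only for the responding side, and we make no claim about the complexity of finding an optimal bundle offer. It would be interesting to achieve a constant with dominant strategies on both sides and budget balance in expectation, or with a polynomial-time mechanism. Finally, Theorem~\ref{thm:lower} bounds the profit of curve offers, but not the surplus they leave to the responders. Whether supply and demand curves alone can guarantee a constant fraction of the gains from trade remains open.

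\end{document}
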